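# Optimal Error Rates for Interactive Quantum Coding

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to run a two-party quantum protocol over a quantum channel on which an adversary corrupts a $\rho$ fraction of the transmissions. The parties share neither entanglement nor a key. The best previous coding scheme, due to Brassard, Nayak, Tapp, Touchette and Unger, tolerates $\rho<1/6$ and is not computationally efficient.

We show that the optimal error rate for a fixed order of speaking is exactly $1/3$. For protocols with classical inputs it is exactly $1/2$, twice the optimum for a classical channel. Our schemes use a constant-size alphabet and linear communication, run in polynomial time, and have exponentially small error.

We obtain these results by carrying the reduction of Ghaffari and Haeupler from unique decoding to list decoding over to quantum channels. The parties distill entanglement with every partner that list decoding suggests, and identify the real partner by a confidence score that the adversary cannot afford to fake.

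## 1 Introduction

An interactive coding scheme turns an $n$-round protocol for a noiseless channel into an $N$-round protocol that has the same outcome even if $\rho N$ transmissions are corrupted. Its main parameters are the tolerable error rate $\rho$, the communication $N$, and the running time.

For classical channels with a large constant alphabet and a fixed order of speaking, the optimal error rate is known. Schulman [Sch96] achieved a constant $\rho$ with $N=O(n)$. Braverman and Rao [BR11] reached $1/4-\epsilon$, which is optimal, and Ghaffari and Haeupler [GH14] did so efficiently. The threshold rises to $1/2$ if the parties share a secret key [FGOS15] or may output a list [GHS14, GH14].

One-way quantum communication is also understood. Exact codes correct at most a $1/4$ fraction of errors. Codes with exponentially small error approach $1/2$ [CGS05], even over constant alphabets [BGG24].

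Interactive quantum communication is harder, because a lost quantum message cannot be resent. Brassard, Nayak, Tapp, Touchette and Unger [BNTTU14] gave the first coding schemes. With perfect pre-shared entanglement they tolerate the optimal rate $1/2-\epsilon$. In the *plain model*, where nothing is shared, they tolerate $1/6-\epsilon$. Later work [LNSTYY18, Sha20] achieved communication rates close to one for small $\rho$. To our knowledge, $1/6$ has remained the best error rate in the plain model, against an easy upper bound of $1/2$.

Our first result doubles this rate.

**Theorem 1.1.** *For every constant $\epsilon>0$ there is a coding scheme in the plain model that simulates any $n$-round quantum protocol against error rate $1/3-\epsilon$. It uses $N=O(n)$ alternating transmissions of constant dimension, runs in polynomial time, and has error at most $2^{-N}$.*

The inputs in Theorem 1.1 may be unknown quantum states. In quantum communication complexity the inputs are classical, and then more is possible.

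**Theorem 1.2.** *For quantum protocols with classical inputs, the same guarantees are achievable against error rate $1/2-\epsilon$.*

Theorem 1.2 preserves the joint output state, including any entanglement. It also applies to classical protocols, which therefore tolerate twice as many errors on a quantum channel as on a classical one. Both rates are optimal.

**Theorem 1.3.** *Consider any $N$-round scheme in the plain model with a fixed order of speaking and any alphabet.*

- *(A) If the task is to swap two qubits, corrupting $\lceil N/3\rceil$ rounds can force error at least $1/4$.*
- *(B) If the task is to exchange two classical bits, corrupting $\lfloor N/2\rfloor$ rounds can force error at least $1/2$.*

**Remark 1.4.** The dimension of our transmissions depends on $\epsilon$. We do not determine the optimal rates for single-qubit transmissions or for an adaptive order of speaking.

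### 1.1 Techniques

#### 1.1.1 Reducing Unique Decoding to List Decoding

Our starting point is the reduction in [GH14]. There the parties list decode in constantly many blocks and choose among the candidates by accumulated confidence. For computationally bounded adversaries, that paper describes the candidates as different personalities and tells them apart by digital signatures.

We show that a quantum channel supplies an information-theoretic substitute for such signatures. Reading a transmission counts as corrupting it, so a key sent in an uncorrupted round is both correct and secret. We tag each message under a different key for each round, and define a confidence that is essentially the number of corruptions needed to fake the message. A candidate whose confidence exceeds the adversary's budget must be real.

Using tags to select from a list goes back to [Gur03, Lan04]. Tags under many keys appear in robust secret sharing [RB89]. One-way quantum codes use such ideas as well [CGS05, LS08, BGG24]. What we add is a score that accumulates over both directions of the channel and tells a party, during the execution, that it is safe to act.

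#### 1.1.2 From Lists to Quantum Protocols

A party cannot give a copy of its quantum input to every personality, but it can distill entanglement with each of them. We do this with standard tools [BDSW96, LC99, BCGST02], and both parties later identify one attempt that succeeded.

They then simulate the protocol by teleportation, undoing wrong steps as in [BNTTU14]. Tags turn almost all errors into erasures [FGOS15], and hashing reconciles the parties' records [Hae14, LNSTYY18]. We give a self-contained version that survives long erasures and lets the parties start at different times. Its method for tracking lengths is similar in spirit to synchronization strings [HS17].

### Organization

Section 2 defines the setting, and Section 3 shows that it suffices to consider static adversaries. Section 4 presents the reduction, Section 5 the entanglement distribution, and Section 6 the simulation. Section 7 proves Theorems 1.1 and 1.2. Appendix A proves Theorem 1.3.

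## 2 Interactive Coding Settings

We use the plain model of [BNTTU14].

**Canonical Form.** Alice holds a register $A$ and Bob a register $B$. They pass a qubit $C$ back and forth, starting at Alice. A protocol is a sequence of unitaries $U_1,\dots,U_n$ with $n$ even, where $U_j$ acts on $AC$ for odd $j$ and on $BC$ for even $j$. We assume
$$U_n\cdots U_1=U\otimes I_C .$$
Any protocol exchanging $O(n)$ qubits can be brought into this form with $O(n)$ rounds. One purifies its measurements, pads it, and has Alice swap the actual message qubit into $C$ at the start and out of $C$ at the end.

Each party has oracle access to its own $U_j^{\pm1}$ at unit cost. In a protocol with *classical inputs*, each $U_j$ depends on its owner's input and $AB$ starts in $|0\rangle$. In that case we regard $U$ as the isometry from a one-dimensional space that prepares the output state.

**Adversaries.** In round $t$ of a scheme, the speaker sends a $q$-dimensional register $Q_t$. The adversary applies an isometry $W_t$ to $Q_t$ and its own memory $E$, which may grow. It has *error rate* $\rho$ if
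$$W_N\cdots W_1=\sum_{H}H\otimes F_H, \tag{1}$$
where $H$ ranges over the Pauli operators on $Q_1\cdots Q_N$ that are nontrivial on at most $\rho N$ registers, and each $F_H$ acts on the memory. The adversary may thus choose its rounds adaptively and in superposition. Measuring or copying a register counts as corrupting it.

**Robust Simulation.** A scheme has *error* at most $\delta$ if its output is within trace distance $\delta$ of the output of $U$, jointly with a reference system. This must hold for every initial state of the inputs, $E$ and the reference.

A *history* fixes all random choices and measurement outcomes. It is *exact* if its Kraus operator has the form $U\otimes\Gamma$, where $\Gamma$ maps $E$ to the registers other than the outputs.

**Observation 2.1.** *If the histories that are not exact always have total probability at most $p$, then the error is at most $p$.*

*Proof.* The operators $\Gamma$ of the exact histories satisfy $\sum\Gamma^\dagger\Gamma\le I$. These histories therefore contribute to the output an operator that is at most the ideal output state and has trace at least $1-p$. ∎

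**Conventions.** In our schemes Alice speaks in the odd rounds and Bob in the even rounds. Each transmission consists of constantly many *tracks* of constant size. Classical tracks are prepared and measured in the computational basis. We assume that $N$ is large, and call a probability *negligible* if it is $O(2^{-20N})$.

We often use the following union bound. Suppose each of at most $N$ events has probability at most $p$ given the earlier ones. Then $\gamma N$ or more of them occur with probability at most $2^Np^{\gamma N}$. This is negligible if $p$ is a small enough constant.

**Tags.** A *key* is a uniform pair $(u,v)$ over a field $\mathbb F$ of characteristic two. The *tag* of $z\in\mathbb F$ is $uz+v$. The tag is independent of $u$. Hence, given $z$ and its tag, a guess for the tag of any $z'\neq z$ is right with probability $1/|\mathbb F|$.

We also use three known constructions.

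**Fact 2.2** ([GI03, ABNNR92]). *For every $\eta>0$ there is an $L$ with the following property. For every constant $c$ and all large $m$, there is a code from $cm$ bits to $m$ symbols of constant size with relative distance at least $1-\eta$. At most $L$ codewords agree with any given word in $\eta m$ or more positions. Encoding, and listing these codewords, take polynomial time.*

The bound $L$ does not depend on $c$, since longer messages are handled by grouping consecutive symbols.

**Fact 2.3** (e.g., [DHLV23], with padding). *There are $\kappa,\zeta>0$ such that for all large $\ell$ an explicit stabilizer code encodes at least $\kappa\ell$ qubits into $\ell$ qubits. Any Pauli error of weight at most $\zeta\ell$ can be found from its syndrome, up to a stabilizer, in polynomial time.*

**Fact 2.4** ([NN93, AGHP92]). *From $O(b+\log r)$ uniform bits one can generate $r$ bits in polynomial time such that any $k$ linearly independent parities of them all vanish with probability at most $2^{-k}+2^{-b}$.*

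## 3 Warm Up: Static Adversaries

A *static* adversary fixes a set $S$ of rounds in advance. It acts arbitrarily on those rounds and has no access to the others, which we call *clean*.

### 3.1 Why Static Adversaries Suffice

**Lemma 3.1.** *Let $N\ge6$. If a scheme has error at most $2^{-6N}$ against every static adversary with $|S|\le\rho N$, then it has error at most $2^{-N}$ against every adversary of error rate $\rho$.*

*Proof.* Purify the parties, so that an execution is an isometry $V$. Define the seminorm
$$d(V)=\min_\Gamma\|V-U\otimes\Gamma\|,$$
using the operator norm. We first relate it to the error $\delta$ of $V$.

By [KSW08, Theorem 1], two channels at diamond distance $2\delta$ have Stinespring isometries within $\sqrt{2\delta}$ of each other. Hence $d(V)\le\sqrt{2\delta}$. Conversely, let $\Gamma$ attain $d=d(V)\le1$. Replacing $V$ by $U\otimes\Gamma$ changes the output by at most $3d$ in trace norm. Also $\|\Gamma^\dagger\Gamma-I\|\le3d$, so the new output is within trace norm $3d$ of the ideal one. Thus $\delta\le3d(V)$.

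Now take an adversary of error rate $\rho$, and expand $W_t=\sum_PP\otimes F_{t,P}$ over Pauli operators. Then $F_H=F_{N,H_N}\cdots F_{1,H_1}$. By uniqueness of the Pauli expansion, $F_H=0$ whenever $H$ has weight above $\rho N$. By linearity $V=\sum_HV_H\otimes F_H$, where $V_H$ is the execution with the fixed errors $H$.

Let $V^S$ be the part of this sum in which $H$ is supported inside $S$. It arises from applying $W_t$ for $t\in S$ and $F_{t,I}$ for $t\notin S$. The operator $F_{t,I}=\mathrm{Tr}_{Q_t}(W_t)/q$ is a contraction on the memory, so it is one outcome of a measurement of the memory. Therefore $V^S$ is an execution against a static adversary, followed by a projection on that adversary's memory. Such a projection does not increase $d$. So $d(V^S)\le\sqrt2\cdot2^{-3N}$ whenever $|S|\le\rho N$.

By inclusion–exclusion,
$$V=\sum_{|T|\le\rho N}\ \sum_{S\subseteq T}(-1)^{|T\setminus S|}\,V^S .$$
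There are at most $3^N$ terms. The error is thus at most $3\sqrt2\,(3/8)^N\le2^{-N}$. ∎

### 3.2 High-Level Intuition

Suppose every round carries a fresh key. The real partner knows the keys of all clean rounds, while the adversary knows at most $\rho N$ keys. Once more than $\rho N$ clean rounds have passed, the real partner can prove its identity.

With quantum inputs, the parties must wait for this proof before releasing anything. They then need the remaining clean rounds to outnumber the corrupted ones. Of the $(1-\rho)N$ clean rounds, $\rho N$ are spent on identification, so the condition is $1-2\rho>\rho$, or $\rho<1/3$.

With classical inputs they need not wait. They run a separate copy of the protocol with each personality and identify the right one at the end. The condition becomes $1-\rho>\rho$, or $\rho<1/2$.

## 4 Reducing Unique Decoding to List Decoding

Fix $0<\epsilon<1/10$ and $\rho\in\{1/3-\epsilon,\ 1/2-\epsilon\}$. Fix a static adversary with $|S|\le\rho N$. Put $K=\lceil16/\epsilon\rceil$ and $\eta=\epsilon/20$, and take $L$ from Fact 2.2.

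We divide the $N=2Km$ rounds into $K$ *blocks* of $2m$ rounds. A block is *good* if at most $(1-\epsilon)m$ of its rounds lie in $S$. Each party has at least $\epsilon m$ clean rounds in a good block. Let $\mathrm{cl}(T)$ be the number of clean rounds among the first $T$.

### 4.1 Results

At the start of each block, each party chooses a classical *block message* of $O(N)$ bits. At the end of the block, the other party obtains a list of $L$ *candidates* for it. At that time, or at the end of any later block, it may *confirm* a candidate.

**Theorem 4.1.** *There is a polynomial-time scheme on constantly many classical tracks with the following properties, whatever happens on the other tracks.*

- *(a) In every good block, both lists contain the message that was sent.*

*Except with negligible probability:*

- *(b) Every confirmed candidate equals the message that was sent.*
- *(c) Let $T$ be the last round of a block, with $\mathrm{cl}(T)\ge(\rho+\epsilon/2)N$. Then the messages of all good blocks up to round $T$ are confirmed by then.*

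### 4.2 Coding Scheme

Each of the $2K$ block messages has its own track and its own keys. Consider a message $M$ of block $i$. Let $(c_1,\dots,c_N)$ be its encoding by Fact 2.2, viewed over a large enough constant field $\mathbb F$. The *sender* and *receiver* below are those of $M$.

**Encoding.** The track is used in three phases.

1. In each round $t$ before block $i$, whoever speaks sends a fresh key. Each party records the key it sent or received as its version of key $t$.
2. At the start of block $i$, the sender tags $c_t$ under its version of key $t$, for every earlier round $t$. It encodes $M$ and these tags into $m$ symbols by Fact 2.2, and sends them during the block. The receiver list decodes, padding the list to length $L$. Each candidate comes with its own tags.
3. In each of its rounds $t$ after block $i$, the receiver sends a fresh key. In round $t+1$ the sender answers with $c_t$, tagged under the key it received.

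**Decoding.** Let $M'$ be a candidate with encoding $(c'_t)$. Its *confidence* is the sum of the following contributions.

- A round $t$ before block $i$ contributes $1$ if the candidate's $t$-th tag is the tag of $c'_t$ under the receiver's version of key $t$. Otherwise it contributes $0$.
- A completed pair $(t,t+1)$ of the third phase contributes $1$ if the answer's tag is invalid under the key the receiver sent. If the tag is valid, the pair contributes $2$ when the answer carries $c'_t$, and $0$ otherwise.

We call these rounds and pairs *units*. The receiver confirms a candidate once its confidence exceeds $(\rho+4\eta)N$.

### 4.3 Analysis

*Proof of Theorem 4.1.* In a good block at least $\epsilon m\ge\eta m$ symbols of the codeword arrive intact. So $M$ is listed with its true tags, which gives (a).

Call a round $t$ before block $i$ *forged* for a candidate if it is clean, $c'_t\ne c_t$, and it contributes $1$. Call a pair $(t,t+1)$ *forged* if $t$ is clean and the answer is valid but carries a symbol other than $c_t$.

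Until the end of block $i$, the keys of clean rounds affect the execution only through the tags. Given the tags and the list, the first components of these keys are still independent and uniform. So for each candidate, the rounds are forged independently, each with probability at most $1/|\mathbb F|$. Each pair uses a fresh key, and is forged with probability at most $1/|\mathbb F|$ given the past. We may therefore assume that at most $\eta N$ pairs are forged, and at most $\eta N$ rounds for each candidate.

For (b), let $M'\ne M$. Consider a unit that is not forged and has $c'_t\ne c_t$. We claim that it contributes at most its number of corrupted rounds.

- A clean single round contributes $0$, and a corrupted one at most $1$.
- A pair of clean rounds has a valid answer carrying $c_t$, and contributes $0$.
- Suppose a pair has exactly one corrupted round. If $t+1$ is clean, the answer carries $c_t$. If $t$ is clean, the answer is invalid or carries $c_t$, because the pair is not forged. In both cases it contributes at most $1$.
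- A pair of corrupted rounds contributes at most $2$.

A forged unit exceeds this bound by at most $1$. Each of the at most $\eta N$ units with $c'_t=c_t$ exceeds it by at most $2$. The confidence of $M'$ is thus at most $|S|+4\eta N$, and $M'$ is never confirmed.

For (c), take $M$ with its true tags. By the same cases, a unit that is not forged contributes at least its number of clean rounds. A forged pair falls short of this by $1$. The units cover all rounds up to $T$, except block $i$ and at most two more. Since $2m+2\le\epsilon N/8$, the confidence is at least
$$\mathrm{cl}(T)-\epsilon N/8-\eta N>(\rho+4\eta)N. \qquad ∎$$

## 5 List-Decodable Entanglement Distribution

We now use block messages to distill entanglement before the parties know which candidates are real. Each attempt guesses two list entries.

A *thread* is a tuple $\theta=(i,j,i',j')$ with $1\le i<i'\le K$ and $j,j'\in[L]$. It guesses that Bob's $j$-th candidate in block $i$ and Alice's $j'$-th candidate in block $i'$ are correct. There are constantly many threads, and each has its own track and qubits.

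### 5.1 Coding Scheme

Let $c$ be any constant, let $s$ be a large enough constant, and put $\ell=\lceil\epsilon m\rceil$. Thread $\theta$ runs as follows.

1. In each of her rounds before block $i$, Alice prepares a *packet* of $2s$ EPR pairs and sends one half of each pair.
2. At the start of block $i$, she draws an independent uniform Clifford unitary $G$ on $2s$ qubits for each packet. She applies its complex conjugate $\overline G$ to her halves and measures the last $s$ qubits. She includes the unitaries and outcomes in her block message.
3. After block $i$, Bob reads these data from his $j$-th candidate. He applies $G$ to each packet and measures the last $s$ qubits. A packet *passes* if his outcomes match the reported ones. If fewer than $\ell$ packets pass, the thread is *dead*.
4. Otherwise Bob arranges the unmeasured qubits of the first $\ell$ passing packets in $s$ rows of length $\ell$, with one packet per column. To each row he applies the inverse of a Clifford encoder for the code of Fact 2.3, and he measures the syndrome qubits.
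5. In his message of block $i'$, Bob reports whether the thread is dead, which packets he chose, and his outcomes.
6. After block $i'$, Alice reads this report from her $j'$-th candidate. She applies the conjugate circuit to her corresponding rows and measures the syndrome qubits. For each row she decodes the XOR of the two outcomes as a syndrome, and undoes the logical part of the error she finds.

Each party keeps $cN$ of the logical qubits as its *register* for $\theta$. This is possible when $s\kappa\ell\ge cN$. If the thread is dead or the data are malformed, the register is set to $|0\cdots0\rangle$.

Every block message also contains all earlier block messages and lists of its sender. Since $K$ and $L$ are constants, block messages still have $O(N)$ bits.

A thread is *valid* if both guessed candidates equal the messages sent and the thread is not dead. The *principal thread* $\theta^*$ is the first valid thread in the lexicographic order of $(i',i,j,j')$. Whether $\theta=\theta^*$ is determined by the messages and lists of blocks $1,\dots,i'$.

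Suppose a party has confirmed a candidate from block $k$. Taking it to be correct, the party knows all messages and lists of the blocks before $k$. If these show a valid thread with $i'<k$, the party *names* the first one. A party names a thread only once. If all confirmed candidates are correct, the only thread that can be named is $\theta^*$.

### 5.2 Analysis

**Theorem 5.1.**

- *(a) If $k_1<k_2<k_3$ are good blocks, then $\theta^*$ exists and has $i'\le k_3$.*
- *(b) Suppose a referee tests the two registers of $\theta^*$ as soon as they are produced, by projecting onto $cN$ EPR pairs. The probability that $\theta^*$ exists and the test fails is negligible.*

*Proof.* Let $\Phi$ denote a tensor power of EPR pairs, and put $\Phi_P=(I\otimes P)\Phi$ for a Pauli operator $P$. These states form the Bell basis. For a Clifford unitary $G$,
$$(\overline G\otimes G)\,\Phi_P=\Phi_{GPG^\dagger}. \tag{2}$$
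If both halves of a pair in such a state are measured, the XOR of the outcomes is the bit-flip part of the Pauli operator on that pair.

For (a), take $i=k_2$ and $i'=k_3$. By Theorem 4.1(a) there are indices $j,j'$ of correct candidates. Block $k_1$ delivers at least $\ell$ packets in clean rounds, and by (2) they all pass. So this thread is valid.

For (b), it suffices to treat one fixed thread $\theta$. Modify the execution so that steps 3 and 6 of $\theta$ use the true messages. This changes nothing on the event that $\theta$ is valid. We bound the probability, in the modified execution, that $\theta$ is not dead and fails the test.

All packets are delivered before the unitaries $G$ are drawn, and afterwards only steps 2–6 touch them. Their joint state at that point is arbitrary but independent of these unitaries. The later steps use only XORs of measurement outcomes, and discard the measured qubits. So they consist of measurements that are diagonal in the Bell basis and of unitaries that permute this basis up to phases. The final test is diagonal too. Measuring all packets in the Bell basis before step 2 therefore leaves the failure probability unchanged.

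After this measurement each packet is in a state $\Phi_P$. If $P\ne I$, then $GPG^\dagger$ is a uniform non-identity Pauli operator, up to sign. Such a packet passes with probability
$$\frac{2^{3s}-1}{2^{4s}-1}\le2^{-s},$$
independently of the other packets. Except with probability $2^N2^{-s\zeta\ell}$, fewer than $\zeta\ell$ such packets pass. This probability is negligible for large $s$.

In the remaining case each row carries a Pauli error of weight below $\zeta\ell$. By (2), the XOR in step 6 is its syndrome. Alice corrects the error, and the test succeeds. ∎

## 6 Simulation with Polynomial Computational Complexity

In this section the parties share $cN$ perfect EPR pairs and alternately send classical symbols for $N$ rounds.

An *environment* reads all symbols, may alter any of them, and decides when each party *wakes up*. It is an arbitrary quantum process with no access to the parties' registers, though it may be entangled with their inputs. A sleeping party sends $\bot$ and does nothing else. Once awake, it stays awake.

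A *window* consists of $2w$ consecutive rounds starting with one of Alice's, where $w\ge2$. It is *open* if both parties are awake throughout and at most $w-2$ of its symbols are altered.

**Theorem 6.1.** *For every constant $0<\beta<1$ there are a constant $c$ and a polynomial-time scheme over a constant alphabet such that the following holds for $n\le\beta N/2$ and every environment. Outside an event of negligible probability, every history with at least $\beta N$ disjoint open windows is exact.*

Put $D=\lceil16/\beta\rceil$ and $\gamma=\beta/(64(D+1))$.

### 6.1 Moves, Logs and the Stack

Set $U_j=I$ for $j\notin[n]$. Each party has an integer counter, initially $0$. Alice's *letter* $a$ applies $U_{2i+1}$ and raises her counter from $i$ to $i+1$. Bob's letter $b$ applies $U_{2i+2}$ and raises his counter from $i$ to $i+1$. The inverses $a^{-1}$ and $b^{-1}$ are also letters of Alice and Bob, respectively. The parties aim to apply the word $\tau=(ba)^N$, which is the protocol followed by identity steps.

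A *move* $vP$ applies a Pauli operator $P$ to $C$ and then a letter $v$ of the speaker. In round $t$, the speaker makes at most one move and then teleports $C$ using EPR pair $t$. So $C$ is a fresh qubit in round $1$, and afterwards is the speaker's half of pair $t-1$. The teleportation applies to $C$ the Pauli operator given by the measurement outcome. The speaker appends its move and outcome to its *log*. There are $36$ possible log entries.

Let $g$ be the product of all moves and outcomes so far, in the order of the rounds. The *stack* is a list of pairs $(v_1,P_1),\dots,(v_r,P_r)$, top first, such that up to a phase
$$(v_rP_r)\cdots(v_1P_1)\,g=\tau. \tag{3}$$
Initially it holds the $2N$ letters of $\tau$ with trivial Pauli operators. The following updates preserve (3).

- An outcome $P$ is multiplied into $P_1$.
- The move $v_1P_1$ is *right*. It pops the top pair.
- Any other move $vP$ is *wrong*. It multiplies $P$ into $P_1$ and then pushes $(v^{-1},I)$.

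The stack never becomes empty, and it can be computed from the two logs.

### 6.2 Coding Scheme

On waking, a party measures all but $N$ of its EPR halves to obtain shared random bits. It also performs the teleportations of the rounds it slept through, and logs them with no move.

The shared bits provide one tag key for each round and a seed for hash functions $h_1,\dots,h_N$. We encode integers up to $DN$ and logs of length up to $DN$ injectively as bit vectors of a fixed length $O(DN)$. Each $h_t$ multiplies such a vector by a binary matrix with $s$ rows, where $s$ is a large constant. The entries of all matrices come from Fact 2.4 with $b=sN$. In total $O(N)$ shared bits suffice.

Each party keeps a *copy* of the other's log, initially empty. A *command* tells it to append at most $D$ given entries to the copy, to delete the last entry if there is one, or to do nothing. In round $t$, an awake speaker with log $x$ and copy $\hat y$ proceeds as follows.

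1. It *accepts* the message of round $t-1$ if that message is well formed and its tag is valid. Write an accepted message as $(\mu,\varphi,\mathrm{cmd},\chi)$. The speaker executes $\mathrm{cmd}$ on $\hat y$.
2. Suppose it accepted, $\chi=h_{t-1}(\hat y)$, and $\hat y$ has one entry for each earlier round of the other party. Then it computes the stack from $x$ and $\hat y$. If the top letter is its own, it makes the move on top.
3. It teleports $C$ and extends $x$.
4. If it did not accept, its new command is to do nothing. Otherwise it computes an estimate $p$ of the length of the other party's copy, as described below. If $p\le|x|$ and $\varphi=h_{t-1}(x[1..p])$, the new command appends the next $\min(D,|x|-p)$ entries of $x$. If not, the new command deletes.
5. It sends $(h_t(|\hat y|),\ h_t(\hat y),\ \text{new command},\ h_t(x))$, tagged under key $t$.

**Estimating Lengths.** We describe Alice's estimate after Bob's round $t$. Bob's estimate is symmetric. A *walk* is a sequence of nonnegative integers $p_0=0,p_2,\dots,p_t$ whose steps have absolute value at most $D$. It scores a point at each even $u\le t$ for which Alice accepted a message with first field $h_u(p_u)$. She finds a walk of maximum score by dynamic programming and uses its endpoint as her estimate.

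The whole scheme takes polynomial time.

### 6.3 Analysis

A message is *delivered* if an awake party sent it and it was accepted unaltered. It is *forged* if it was accepted but not delivered.

We analyze Bob's copy of Alice's log. The other direction is symmetric. Let $\hat x_t$ be this copy at the end of an even round $t$, and let $\lambda_t=|\hat x_t|$. The lengths $\lambda_t$ form a walk. Let $x$ be Alice's final log. We consider three types of sequences of pairs, indexed by rounds:

- (i) $(\lambda_t,p_t)$ for even $t$, where $p_0=0$ and each $p_t$ is within $D$ of $p_{t-2}$ or of $\lambda_{t-2}$;
- (ii) $(\hat x_t,\ x[1..\lambda_t])$ for even $t$;
- (iii) $(\hat x_{t+1},\ x[1..(t+1)/2])$ for odd $t$.

Undefined pairs are omitted. A *collision* is a round $t$ whose pair consists of two different objects with the same value under $h_t$.

**Lemma 6.2.** *Except with negligible probability, at most $\gamma N$ messages are forged, and every sequence of type (i), (ii) or (iii), in either direction, has at most $\gamma N$ collisions.*

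*Proof.* We may assume that the shared bits are measured at the outset, since these measurements commute with everything before them. Each key tags at most one message. So each message is forged with probability at most $1/|\mathbb F|$ given the past, and a large constant field gives the first claim.

There are $2^{O(DN)}$ possible sequences, whatever the hash functions are. For type (i) this follows from the bound on the steps. A sequence of type (ii) or (iii) is determined by $x$ and the commands Bob executed.

For a fixed sequence, collisions in $\lceil\gamma N\rceil$ given rounds impose $s\lceil\gamma N\rceil$ independent parity conditions. By Fact 2.4 they hold with probability at most $2\cdot2^{-s\gamma N}$. A union bound over sequences and sets of rounds is negligible for large $s$. ∎

From now on we assume the conclusions of Lemma 6.2.

**Lemma 6.3.** *At most $2\gamma N$ of Bob's delivered messages are followed by a wrong estimate of Alice.*

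*Proof.* Let $t$ be the last round of such a message, and let $p$ be the walk that Alice chose. Let $u<t$ be the last index with $p_u=\lambda_u$. Replacing $p$ by $\lambda$ on $(u,t]$ gives another walk. So $p$ scores at least as much on $(u,t]$ as $\lambda$ does, and $\lambda$ scores at every delivered message. Each point of $p$ in this interval comes from a forged message or from a collision between $p$ and $\lambda$.

Repeat this with the last such message in a round at most $u$, and so on. We obtain disjoint intervals that cover all the messages in question. Combine the chosen walks on these intervals with $\lambda$ elsewhere. Paired with $\lambda$, the result is a sequence of type (i). Hence the intervals contain at most $\gamma N+\gamma N$ delivered messages of Bob. ∎

For even $t\le N-2$, *exchange* $t$ consists of Bob's message $t$, Alice's message $t+1$, and Bob's step 1 in round $t+2$. We include $t=0$, whose first message is absent. An exchange is *complete* if both messages are delivered. It *succeeds* if Bob's copy then equals Alice's current log.

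**Lemma 6.4.** *At most $\beta N/8$ complete exchanges do not succeed.*

*Proof.* Call exchange $t$ *faulty* if one of its messages is forged, if message $t$ is delivered and the estimate is wrong, or if sequence (ii) has a collision at $t$. By Lemmas 6.2 and 6.3, at most $4\gamma N$ exchanges are faulty.

At any moment, let $x$ and $\hat x$ be the current log and copy. Let $r$ be the length of their longest common prefix, and put
$$\Psi=(|\hat x|-r)+\frac{|x|-r}{D}.$$
This potential starts at $0$ and is never negative. The growth of $x$ raises it by at most $N/D$ in total. Any command raises it by at most $D$.

An exchange that is neither faulty nor complete leaves $\hat x$ unchanged. In a complete exchange that is not faulty, Alice orders an append exactly when $\hat x$ is a prefix of $x$. A deletion then removes a wrong entry and lowers $\Psi$ by $1$. An append either lowers $\Psi$ by $1$ or makes $\hat x=x$, and it never raises $\Psi$.

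The number of complete exchanges that do not succeed is therefore at most
$$4\gamma N+4\gamma DN+N/D\le\beta N/8. \qquad ∎$$

*Proof of Theorem 6.1.* A party with a correct copy never makes a wrong move. A move based on an incorrect copy requires a forged message or a collision of type (iii). So the number $e$ of wrong moves is at most $3\gamma N$.

An open window contains $w$ disjoint Alice–Bob pairs of consecutive rounds, and $w-1$ disjoint Bob–Alice pairs. It therefore contains an unaltered pair of each kind. Unless the window ends at round $N$, these pairs give a complete exchange in each direction. By Lemma 6.4, at least $3\beta N/4-1$ of the open windows have a successful complete exchange in both directions.

Both exchanges finish between the third round of the window and the first round after it. These ranges are disjoint for disjoint windows. Some move is made in each such range. Otherwise the top letter would stay the same throughout, and its owner would compute the true stack and move.

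Thus there are at least $3\beta N/4-1-e$ right moves. At most $e$ of them pop a pushed letter. The number $k$ of original letters popped is therefore
$$k\ge3\beta N/4-1-2e\ge n+2e,$$
where we used $4e\le\beta N/8$, $\beta N/8\ge1$ and $n\le\beta N/2$.

The final stack consists of the last $2N-k$ letters of $\tau$, below at most $e$ pushed letters. Among the original letters, only the topmost can carry a nontrivial Pauli operator. By (3), $g$ therefore equals the first $k$ letters of $\tau$, followed by a product of Pauli operators on $C$ and at most $e$ letters.

The first $k$ letters apply $U_n\cdots U_1$ and bring both counters to at least $n/2+e$. The other letters cannot bring a counter below $n/2$, so they apply only identity steps. Hence $g$ acts on $ABC$ as $U$ tensored with a Pauli operator on $C$.

Finally, both parties woke up, so all $N$ teleportations were performed. Operations of different parties commute, so we may order them by round even if some were performed late. By the teleportation identity, the history acts on $ABC$ as a scalar multiple of $g$. The environment interacts with the parties only through classical data that the history fixes, so it contributes a separate tensor factor. The history is exact. ∎

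## 7 Proving the End Results

Put $w=\lceil2/\epsilon\rceil$ and $\beta=\epsilon/(4wK)$. Take $c$ from Theorem 6.1 and use it in Section 5. Choose $m=O(n)$ to be a large enough multiple of $w$, so that $n\le\beta N/2$.

**Lemma 7.1.**

- *(a) If a set of blocks has at least $2\epsilon N$ more clean rounds than corrupted rounds, then it contains at least five good blocks.*
- *(b) A good block in which both parties are awake contains at least $\beta N$ disjoint open windows.*

*Proof.* A block that is not good has a surplus of fewer than $2\epsilon m$ clean rounds. Together these blocks have a surplus of at most $\epsilon N$. A good block has a surplus of at most $2m$. So there are at least $\epsilon N/(2m)=\epsilon K\ge16$ good blocks, which proves (a).

For (b), cut the block into $m/w$ windows. Each window that is not open has at least $w-1$ corrupted rounds. There are at most $(1-\epsilon)m/(w-1)\le(1-\epsilon/2)m/w$ such windows. This leaves at least $\epsilon m/(2w)=\beta N$ open ones. ∎

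Both of our schemes run Sections 4 and 5 and add simulation tracks. They have constant alphabets and run in polynomial time. By Lemma 3.1, it suffices to prove error at most $2^{-6N}$ against static adversaries.

For the analysis we add a referee who sees all classical data. He performs the test of Theorem 5.1(b), and he halts the execution if the test fails or a wrong candidate is confirmed. Both events have negligible probability. By the gentle measurement lemma [Win99], a test that fails with probability $p$ changes the state by $O(\sqrt p)$ in trace distance. So the referee changes the output by $O(2^{-10N})$.

After a successful test, the registers of $\theta^*$ hold perfect EPR pairs in tensor product with everything else. Theorem 6.1 then applies to a simulation that uses them. Its environment consists of the adversary, the referee and all the other tracks.

*Proof of Theorem 1.1.* Let $\rho=1/3-\epsilon$. The scheme has one simulation track. When a party names a thread, it wakes up on this track and uses its register for that thread as its EPR halves. At the end it outputs $A$ or $B$. Unless the referee halts, only $\theta^*$ is ever named, and only after it has been tested.

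Let $T$ be the first end of a block with $\mathrm{cl}(T)\ge(\rho+\epsilon/2)N$. A block has at most $\epsilon N/16$ rounds, so $\mathrm{cl}(T)\le N/3$. After round $T$ there are thus at least $(1/3+\epsilon)N$ clean rounds and at most $(1/3-\epsilon)N$ corrupted ones. By Lemma 7.1(a), there are good blocks $k_1<\dots<k_5$ after $T$.

By Theorem 5.1(a), $\theta^*$ exists and has $i'\le k_3$. By Theorem 4.1(c), except with negligible probability both parties confirm the messages of block $k_4$ at the end of that block. So both have named $\theta^*$ by then, and both are awake in block $k_5$.

By Lemma 7.1(b) and Theorem 6.1, the history is exact except with negligible probability. By Observation 2.1, the total error is $O(2^{-10N})\le2^{-6N}$. ∎

*Proof of Theorem 1.2.* Let $\rho=1/2-\epsilon$. Every thread $\theta$ now has its own simulation track and its own registers $A_\theta,B_\theta$, initialized to $|0\rangle$. Both parties wake up on this track after block $i'$ of $\theta$. They simulate the protocol on their classical inputs, using their registers for $\theta$ as EPR halves. At the end, each party outputs its copy of $A$ or $B$ for the thread it has named. If it has named none, it outputs $|0\rangle$.

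The execution has at least $2\epsilon N$ more clean rounds than corrupted ones, so there are good blocks $k_1<\dots<k_4$. Again $\theta^*$ exists and has $i'\le k_3$. Both parties are therefore awake on its track in block $k_4$. By Lemma 7.1(b) and Theorem 6.1, except with negligible probability the history prepares the correct output in $A_{\theta^*}B_{\theta^*}$, in tensor product with everything else.

Since $\mathrm{cl}(N)\ge(\rho+\epsilon/2)N$, Theorem 4.1 shows that, except with negligible probability, both parties confirm the messages of block $k_4$ by the end. Both then name $\theta^*$, and the history is exact. The total error is again at most $2^{-6N}$. ∎

## Appendix A: Impossibility Results

*Proof of Theorem 1.3.* For (B), one party, say Alice, speaks in at most $\lfloor N/2\rfloor$ rounds. The adversary replaces all her transmissions by $|0\rangle$. Bob's output is then independent of her bit, so for one value of that bit he errs with probability at least $1/2$.

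For (A), let $T=\lceil N/3\rceil$. After round $T$ one party, say Alice, speaks at most $(N-T)/2\le N/3$ times. Let her input be half of an EPR pair whose other half is a reference qubit $R$. Let Bob's input be $|0\rangle$. Consider two static adversaries, each of which corrupts at most $T$ rounds.

The first replaces all of Alice's transmissions after round $T$ by $|0\rangle$. Bob's output is then obtained by applying a fixed channel $\Lambda$ to his memory after round $T$.

The second takes over the first $T$ rounds. It runs its own copy of Bob, with input $|0\rangle$, against Alice. Meanwhile it gives the real Bob the state $|0\rangle$ in Alice's rounds and discards what he sends. After round $T$ it leaves the channel alone and applies $\Lambda$ to the memory of its copy. Call the resulting qubit $O'$. The joint state of $R$ and $O'$ equals that of $R$ and Bob's output under the first adversary.

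Suppose the error is below $1/4$ against both adversaries. Let $O$ be Bob's output under the second one. Let $\Pi$ and $\Pi'$ project $RO$ and $RO'$, respectively, onto an EPR pair. In the second execution, both projectors have expectation above $3/4$. But $\|\Pi\Pi'\|=1/2$, and so
$$\|\Pi+\Pi'\|\le1+\|\Pi\Pi'\|=3/2 .$$
This is a contradiction. ∎
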